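\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ba}{\mathcal{B}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Hd}{\dot{\mathcal{H}}}
\newcommand{\Mo}{\mathcal{M}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Sh}{\mathcal{A}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\veps}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}

\title[Energy-critical waves with slowly decaying data]{Global well-posedness for energy-critical wave equations with rough and slowly decaying initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

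\begin{document}

\begin{abstract}
The defocusing energy-critical wave equation in three and four dimensions is shown to be globally well posed for real data of any size in $W^{s,p}\times W^{s-1,p}$, for all $s>\frac12+\frac1p$ and a range of $p>2$. In four dimensions the range is $2<p\le 8/3$. Such data generally have infinite energy on every ball, and the regularity is sharp, up to the endpoint, for analytic well-posedness. The solutions form a global flow on Besov spaces adapted to the half-wave group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Setting}

Let $d\in\{3,4\}$ and $\alpha=\frac{d+2}{d-2}$. We study real-valued solutions to
\begin{equation}\label{eq:NLW}
\begin{cases}
\Box u+u^{\alpha}=0,\quad (t,x)\in\R\times\R^d,\\
u[0]=\ff=(f,g),
\end{cases}
\end{equation}
where $\Box=\partial_t^2-\Delta$ and $u[t]=(u(t),\partial_tu(t))$. This is the quintic equation for $d=3$ and the cubic equation for $d=4$. The conserved energy
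\[
\En(f,g)=\int_{\R^d}\frac12g^2+\frac12|\nabla f|^2+\frac{f^{\alpha+1}}{\alpha+1}\,dx
\]
is invariant under the scaling of the equation. Write $\Hd=\dot H^1(\R^d)\times L^2(\R^d)$ and $S(I)=L^\alpha_t(I,L^{2\alpha}(\R^d))$, and set
\begin{align*}
L\ff(t)&=\cos(t|D|)f+\frac{\sin(t|D|)}{|D|}g,\\
N(u_1,\dots,u_\alpha)(t)&=-\int_0^t\frac{\sin((t-t')|D|)}{|D|}(u_1\cdots u_\alpha)(t')\,dt'.
\end{align*}
We abbreviate $N(u)=N(u,\dots,u)$. A \emph{global solution} to \eqref{eq:NLW} is a function $u$ which lies in $S([-T,T])$ for all $T>0$ and satisfies $u=L\ff+N(u)$.

Global solutions exist for all data in $\Hd$, by the work of Grillakis \cite{Gr1,Gr2} and Shatah--Struwe \cite{SS}. Among $L^2$-based Sobolev spaces, one derivative is the scaling threshold. We ask whether the large data theory persists with fewer derivatives and less decay, if these are measured in $L^p$ for some $p>2$.

\subsection*{Adapted spaces and data of infinite energy}

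Rozendaal and Schippa \cite{RS} used local smoothing to solve nonlinear wave equations with data in $L^p$-based spaces. Since the linear flow does not preserve $W^{s,p}$, they introduced Besov spaces $\Ba^s_{p,q,r}$ which it does preserve, and they deduced sharp local smoothing estimates on $\Ba^s_{p,2,2}$ from the decoupling theorem of Bourgain--Demeter \cite{BD}. Their global results concern the cubic equation in the plane, which is energy-subcritical. These results need enough regularity to make the free evolution bounded, and this is more than their local theory needs. For related local results see \cite{HPRY,LRSY}.

For \eqref{eq:NLW}, global solutions of infinite energy were constructed by Planchon \cite{Pl} for small data in $\dot B^1_{2,\infty}\times \dot B^0_{2,\infty}$, and by Germain \cite{Ge} for classes of large data between this space and $\Hd$. Those data still have one derivative in the $L^2$ scale. Below one derivative, global solutions are known to exist for almost all randomized data, by Pocovnicu \cite{Po} and Oh--Pocovnicu \cite{OP}. We are not aware of an earlier global result for \eqref{eq:NLW} which covers all data in a space of regularity $s<1$.

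\subsection*{Main results}

We obtain such a result, at the regularity at which the local theory begins.

\begin{theorem}\label{thm:Sobolev}
There exist $p_3>2$ and $p_4=8/3$ such that the following holds. Let $d\in\{3,4\}$, $2<p\le p_d$ and
\[
s>\frac12+\frac1p.
\]
Then \eqref{eq:NLW} has a unique global solution $u$ for every $\ff\in W^{s,p}(\R^d)\times W^{s-1,p}(\R^d)$. One has $(u-L\ff)[\,\cdot\,]\in C(\R,\Hd)$, and $\ff\mapsto u\in S([-T,T])$ is real analytic for each $T>0$.
\end{theorem}

No smallness or symmetry is assumed. For $s<\frac12+\frac1p$, Proposition \ref{prop:sharp} shows that the solution map is not smooth at the origin, however short the time interval and whichever Banach space of distributions is used for the solutions.

Theorem \ref{thm:Sobolev} follows from a result on the adapted spaces, where the solution also remains in the space of initial data. Set
\[
s_*(p)=1-\frac{d+1}{2}\Big(\frac12-\frac1p\Big),\qquad X^s_p=\Ba^s_{p,2,2}(\R^d)\times\Ba^{s-1}_{p,2,2}(\R^d).
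\]

\begin{theorem}\label{thm:Besov}
Let $d\in\{3,4\}$, $2<p\le p_d$ and $s>s_*(p)$. Then \eqref{eq:NLW} has a unique global solution $u$ for every $\ff\in X^s_p+\Hd$. One has $(u-L\ff)[\,\cdot\,]\in C(\R,\Hd)$, and for each $T>0$ the map
\[
\ff\mapsto (u,u[\,\cdot\,])\in S([-T,T])\times C([-T,T],X^s_p+\Hd)
\]
is real analytic.
\end{theorem}

The exponent $s_*(p)$ is sharp in the same sense. By finite speed of propagation one can also drop all assumptions at spatial infinity.

\begin{corollary}\label{cor:local}
Let $s>\frac12+\frac1{p_d}$. For all data in $W^{s,p_d}_{\mathrm{loc}}\times W^{s-1,p_d}_{\mathrm{loc}}$, equation \eqref{eq:NLW} has a unique solution on $\R^{1+d}$ which is locally in $L^\alpha_tL^{2\alpha}_x$. In particular, this applies to data which are locally in the H\"older--Zygmund class $C^s\times C^{s-1}$.
\end{corollary}

For $d=4$ the condition is $s>7/8$, and for $d=3$ it includes some $s<1$.

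The main step is the following stability theorem. Let
\[
Z=B^{(5-d)/4}_{4,1}(\R^{1+d})
\]
be the standard Besov space on space-time. Local smoothing controls free waves in this space.

\begin{theorem}\label{thm:stability}
There exist $a_3\ge1/2$, $a_4=1/2$ and $c,C>0$ such that the following holds. Let $E\ge2$, and let $\ff\in\Hd$ and $w\in Z$ satisfy
\[
\En(\ff)\le E,\qquad \|w\|_Z\le cE^{-a_d}.
\]
If $d=4$, suppose also that $\|w\|_{L^{8/3}_tL^{32/5}_x}\le c$. Then
\begin{equation}\label{eq:perturbed}
\Box v+(v+w)^\alpha=0,\qquad v[0]=\ff,
\end{equation}
has a solution $v\in S(\R)$, and $\|v\|_{S(\R)}\le E^C$.
\end{theorem}

To deduce Theorem \ref{thm:Besov}, we truncate each dyadic-parabolic piece of the data according to its size. This gives one part of energy $E$, and another whose free evolution is as small as a negative power of $E$. The splitting respects scaling, so it costs no derivatives. It leads to
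\begin{equation}\label{eq:pd}
p_d=\frac{4(1+2a_d)}{1+4a_d}.
\end{equation}
Splitting arguments of this type go back to Calder\'on \cite{Ca} and Bourgain \cite{Bo1}, and were used for wave equations in \cite{GP,Ge}.

It is essential that the condition on $w$ be polynomial in $E$. The space-time bound of Tao \cite{Ta} for finite energy solutions is exponential in the energy, and standard perturbation theory loses a further exponential. We therefore estimate solutions to \eqref{eq:perturbed} directly.

For $d=4$ we use null coordinates, in which the wave equation has a Galilean structure in the three transversal variables (see e.g.\ \cite{Su}). In these variables we apply the interaction Morawetz argument of Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}. For earlier interaction Morawetz estimates and quantitative bounds for wave equations, see \cite{Do,DL}.

For $d=3$ we use induction on energy, a method due to Bourgain \cite{Bo2}. Each step lowers the energy by a fixed factor, through spatial cutoffs and Lorentz transformations. The latter were used to lower the energy by Kenig--Merle \cite{KM}.

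\subsection*{Open cases}

We do not treat the endpoint $s=\frac12+\frac1p$. For $p>p_d$, the range $\frac12+\frac1p<s\le\frac12+\frac1{p_d}$ remains open. We have not computed $p_3$, and the value which the proof gives is close to $2$.

\subsection*{Organization}

Section \ref{sec:spaces} contains the linear estimates and the splitting of the data. In Section \ref{sec:forced} we collect facts about the equation with a forcing term. Theorem \ref{thm:stability} is proved in Section \ref{sec:four} for $d=4$ and in Section \ref{sec:three} for $d=3$. In Section \ref{sec:wp} we derive the well-posedness results and their sharpness.

\subsection*{Notation}

We write $\N_0=\{0,1,\dots\}$, $|D|=\sqrt{-\Delta}$ and $\partial=(\partial_t,\nabla_x)$. Data and solutions are real valued. Differences are denoted by $\Delta_hf=f(\cdot+h)-f$. A Lorentz transformation $\Lambda$ is linear and preserves the direction of time, and $|\Lambda|\ge1$ is its operator norm. Norms without a specified domain are taken over the whole space. We write $A\lesssim B$ if $A\le CB$, where $C$ does not depend on the functions involved or on $E$.

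\section{Function spaces}\label{sec:spaces}

\subsection{Definitions}

Let $(\psi_k)_{k\ge0}$ be a Littlewood--Paley decomposition on $\R^d$. For $k\ge1$, split $\psi_k=\sum_\nu\chi^k_\nu$ using a smooth partition of unity into cones of aperture about $2^{-k/2}$. For $k=0$ there is the single piece $\psi_0$. We abbreviate $\Ba^s_p=\Ba^s_{p,2,2}(\R^d)$ and use the equivalent norm from \cite[Proposition 2.4]{RS}:
\[
\|f\|_{\Ba^s_p}=\Big(\sum_{k,\nu}2^{2ks}\|\chi^k_\nu(D)f\|_{L^p}^2\Big)^{1/2},\qquad 2\le p<\infty.
\]
Then $\Ba^s_2=H^s$. Let $\tilde\chi^k_\nu$ be slightly larger cutoffs which equal $1$ on the support of $\chi^k_\nu$. They have bounded overlap, and their kernels are uniformly in $L^1$. Hence
\begin{equation}\label{eq:retract}
(h_{k,\nu})\mapsto\sum_{k,\nu}\tilde\chi^k_\nu(D)h_{k,\nu}
\end{equation}
exhibits $\Ba^s_p$ as a retract of a weighted $\ell^2(L^p)$ space. In particular, these spaces form a complex interpolation scale, and the Schwartz functions are dense in them.

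Set $s(p)=\frac{d-1}{2}(\frac12-\frac1p)$, and let $\veps>0$. We use the following results from \cite[Theorem 1.1, Propositions 2.8 and 3.1]{RS}. The group $e^{it|D|}$ is bounded on $\Ba^s_p$, locally uniformly in $t$. For $2<p\le q<\infty$,
\begin{equation}\label{eq:embed}
W^{s+s(p)+\veps,p}\subseteq\Ba^s_p,\qquad \Ba_p^{s_*(p)+\veps}\subseteq\Ba_q^{s_*(q)+\veps}.
\end{equation}
Finally, on bounded time intervals $I$ one has the local smoothing estimate
\begin{equation}\label{eq:smoothing}
\|e^{\pm it|D|}f\|_{L^4(I\times\R^d)}\lesssim\|f\|_{\Ba_4^{(d-3)/8+\veps}}.
\end{equation}
By density, $\ff\mapsto (L\ff)[t]$ is a strongly continuous group on $X^s_p$.

We also need that the potential energy is finite:
\begin{equation}\label{eq:potential}
\Ba_p^{s_*(p)+\veps}\subseteq L^{\alpha+1},\qquad 2<p\le\alpha+1.
\end{equation}
Indeed, for fixed $k$ the map \eqref{eq:retract} has norm $O(1)$ from $\ell^2(L^2)$ to $L^2$, and norm $O(2^{k(d-1)/4})$ from $\ell^2(L^\infty)$ to $L^\infty$. By interpolation, $\Ba_q^{s(q)+\veps}\subseteq L^q$. Now use \eqref{eq:embed} and the identity $s(q)=s_*(q)$ for $q=\alpha+1$.

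\subsection{Linear estimates}

We use the Strichartz estimates \cite{KT}
\begin{equation}\label{eq:Strichartz}
\|v\|_{L^q_tL^r_x}+\sup_t\|v[t]\|_{\Hd}\lesssim\|v[0]\|_{\Hd}+\|\Box v\|_{L^1_tL^2_x}
\end{equation}
for $(q,r)\in\{(5,10),(4,12)\}$ if $d=3$, and for $(q,r)\in\{(3,6),(2,8)\}$ if $d=4$.

Let $w=\sum_{K\in2^{\N_0}}w_K$ be a Littlewood--Paley decomposition on $\R^{1+d}$, so that $\|w\|_Z=\sum_KK^{(5-d)/4}\|w_K\|_{L^4}$. Bernstein's inequality gives
\begin{align}
\|w\circ\Lambda\|_{S(\R)}&\lesssim|\Lambda|^{1/2}\|w\|_Z&&(d=3),\label{eq:Z3}\\
\|w\|_{L^4_tL^{16/3}_x}&\lesssim\|w\|_Z&&(d=4),\label{eq:Z4}
\end{align}
for every Lorentz transformation $\Lambda$. For $d=4$, H\"older's inequality then yields
\begin{equation}\label{eq:S4}
\|w\|_{S(\R)}\lesssim\|w\|_Z^{1/3}\|w\|_{L^{8/3}_tL^{32/5}_x}^{2/3}.
\end{equation}

\begin{lemma}\label{lem:linear}
Let $\veps>0$ and $\zeta\in C_c^\infty(\R)$. Then
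\[
\|\zeta(t)L\ff\|_Z\lesssim\|\ff\|_{X_4^{s_*(4)+\veps}}.
\]
If $d=4$, then also $\|\zeta(t)L\ff\|_{L^{8/3}_tL^{32/5}_x}\lesssim\|\ff\|_{X_{8/3}^{s_*(8/3)+\veps}}$.
\end{lemma}

\begin{proof}
Set $\gamma=\frac{5-d}4=s_*(4)-\frac{d-3}8$ and $h_k=\zeta\psi_k(D)L\ff$. By \eqref{eq:smoothing}, and by a kernel bound for $k=0$,
\[
\|h_k\|_{L^4}+2^{-k}\|\partial h_k\|_{L^4}\lesssim2^{-k(\gamma+\veps/2)}\|\ff\|_{X_4^{s_*(4)+\veps}}.
\]
Since $\|h\|_Z\lesssim\|h\|_{L^4}^{1-\gamma}\|h\|_{W^{1,4}}^\gamma$, summation in $k$ proves the first estimate. For $d=4$ it implies a bound in $L^4_tL^{16/3}_x$, by \eqref{eq:Z4}. Interpolate this bound, with parameter $1/2$, with the Strichartz estimate from $X^1_2$ to $L^2_tL^8_x$.
\end{proof}

\subsection{Splitting the data}

\begin{lemma}\label{lem:split}
Let $2<p<4$, $\vartheta=2-4/p$ and $\veps>0$, and suppose that $\|\ff\|_{X_p^{s_*(p)+\veps}}\le\delta$. For each $\mu>0$ one can write $\ff=\ff_0+\ff_1$, where
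\[
\|\ff_0\|_{\Hd}\lesssim\delta\mu^{\vartheta},\qquad
\|\ff_1\|_{X_4^{s_*(4)+\veps}}\lesssim\delta\mu^{\vartheta-1},
\]
and where both parts have norm $O(\delta)$ in $X_p^{s_*(p)+\veps}$.
\end{lemma}

\begin{proof}
Let $h\in L^p$ and $\rho>0$. Let $h^0$ be the restriction of $h$ to the set where $|h|>\rho^{-4/p}\|h\|_{L^p}$, and set $h^1=h-h^0$. Then
\[
\|h^0\|_{L^2}\le\rho^\vartheta\|h\|_{L^p},\qquad\|h^1\|_{L^4}\le\rho^{\vartheta-1}\|h\|_{L^p},
\]
and neither part has larger $L^p$ norm than $h$. Apply this to both components of $\chi^k_\nu(D)\ff$, with $\rho=\mu2^{-k(d+1)/8}$. Since $s_*(p)=1-\vartheta\frac{d+1}8$, one has
\[
2^k\rho^\vartheta=2^{ks_*(p)}\mu^\vartheta,\qquad 2^{ks_*(4)}\rho^{\vartheta-1}=2^{ks_*(p)}\mu^{\vartheta-1}.
\]
It remains to sum the pieces using \eqref{eq:retract}, and to take real parts.
\end{proof}

\section{The forced equation}\label{sec:forced}

\subsection{Qualitative theory}

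We begin with a standard perturbation lemma.

\begin{lemma}\label{lem:perturb}
Let $I\ni0$ be an interval and $h\in S(I)$. The equation $u=h+N(u)$ has at most one solution in $S(I)$. If it has a solution with $\|u\|_{S(I)}\le R$, then it is solvable on a ball around $h$ whose radius depends only on $R$. On this ball the solution map is real analytic, with a Lipschitz constant depending only on $R$.
\end{lemma}

\begin{proof}
By \eqref{eq:Strichartz} and H\"older's inequality, $N$ is a bounded multilinear map on $S(I)$. Divide $I$ into finitely many intervals on which the solutions under consideration have small norm, and proceed from one interval to the next. This gives uniqueness. It also shows that $\mathrm{Id}-N'(u)$ is invertible on $S(I)$, with a bound depending only on $R$. Now apply the inverse function theorem.
\end{proof}

Solutions to \eqref{eq:NLW} with data in $\Hd$ are global, and their $S(\R)$ norm is bounded by a nondecreasing function of the energy. See \cite{SS,BG} for $d=3$, and \cite{SS,Na} or \cite[Lemma 4.6]{Po} for $d=4$. We need no information about this function. Now consider
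\begin{equation}\label{eq:forced}
\Box v+v^\alpha=F,
\end{equation}
with $F\in L^1_tL^2_x$ and data in $\Hd$. The quantity $\En(v[t])^{1/2}$ varies by at most $\|F\|_{L^1_tL^2_x}$. Apply Lemma \ref{lem:perturb} on intervals where $F$ is small. It follows that $v$ is global, and that $\|v\|_{S(\R)}$ is bounded in terms of the initial energy and $\|F\|_{L^1_tL^2_x}$.

We call $(v,F)$ a \emph{regular pair} if \eqref{eq:forced} holds and both $F$ and $v[0]$ are smooth and compactly supported. Then $v$ is supported in a set of the form $\{|x|\le|t|+R\}$. By persistence of regularity, $v$ is smooth and $\partial v\in L^\infty_tH^m_x$ for all $m$. In particular, $v$ and $\partial v$ are bounded. The class of regular pairs is invariant under translations, scaling and Lorentz transformations.

It suffices to prove Theorem \ref{thm:stability} for smooth and compactly supported $\ff$ and $w$. Indeed, general $\ff$ and $w$ can be approximated in the norms appearing in the theorem. The approximations of $w$ converge in $S(\R)$, by \eqref{eq:Z3} and \eqref{eq:S4}. Given a uniform bound for the corresponding solutions, Lemma \ref{lem:perturb} with $h=L\ff+w$ allows us to pass to the limit.

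For smooth and compactly supported $\ff$ and $w$, and for $\theta\in[0,1]$, let $v_\theta$ solve \eqref{eq:perturbed} with $w$ replaced by $\theta w$. Then $v_\theta+\theta w$ solves \eqref{eq:forced} with right-hand side $\theta\Box w$. Hence $v_\theta$ is global, and it forms a regular pair with
\[
F_\theta=v_\theta^\alpha-(v_\theta+\theta w)^\alpha.
\]
By Lemma \ref{lem:perturb} and the uniform bounds for higher derivatives, $v_\theta$ and $\partial v_\theta$ depend continuously on $\theta$ in the supremum norm. We will run continuity arguments in $\theta$.

\subsection{Conservation laws}

For a regular pair, set
\[
e=\frac12v_t^2+\frac12|\nabla v|^2+\frac{v^{\alpha+1}}{\alpha+1},\qquad J=-v_t\nabla v,\qquad Q=v_t^2-|\nabla v|^2.
\]
The symmetric tensor with entries
\[
\TT^{00}=e,\qquad\TT^{0j}=J_j,\qquad\TT^{jk}=\partial_jv\,\partial_kv+\delta_{jk}\Big(\frac Q2-\frac{v^{\alpha+1}}{\alpha+1}\Big)
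\]
satisfies
\begin{equation}\label{eq:div}
\operatorname{div}_{t,x}\TT=F\,(v_t,-\nabla v).
\end{equation}
For $|\omega|\le1$, the density of the energy flux through $\{t=t_0+\omega\cdot x\}$ is
\begin{equation}\label{eq:flux}
e-\omega\cdot J=\frac12|\nabla v+\omega v_t|^2+\frac12(1-|\omega|^2)v_t^2+\frac{v^{\alpha+1}}{\alpha+1}.
\end{equation}
By \eqref{eq:div}, the fluxes of $\TT$ through any two spacelike hyperplanes differ by at most $\|F\partial v\|_{L^1}$. Let $\Lambda$ be the boost of norm $\kappa\ge1$ in the direction of a unit vector $\nu$. Then, for all $t$ and $t_0$,
\begin{equation}\label{eq:boost}
\begin{split}
\En((v\circ\Lambda)[t])&\le\frac\kappa2\int(e-\nu\cdot J)(t_0,x)\,dx\\
&\quad+\frac1{2\kappa}\int(e+\nu\cdot J)(t_0,x)\,dx+2\kappa\|F\partial v\|_{L^1}.
\end{split}
\end{equation}

\section{Stability in four dimensions}\label{sec:four}

In this section $d=4$ and $(v,F)$ is a regular pair. Let $H$ be the supremum of the energy fluxes through all hyperplanes $\{t=t_0+\omega\cdot x\}$ with $|\omega|\le1$. By \eqref{eq:div}, and by Fatou's lemma for $|\omega|=1$,
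\begin{equation}\label{eq:H}
H\le\En(v[0])+2\mathcal I,\qquad
\mathcal I:=\sup_{t_0,\,|\omega|\le1}\Big|\int_{\{t<t_0+\omega\cdot x\}}Fv_t\Big|.
\end{equation}

\subsection{An estimate in null coordinates}

Given an orthonormal frame in $\R^4$, write $x=(x_1,y)$ with $y\in\R^3$, and set $\tau=t-x_1$ and $\lambda=(t+x_1)/2$. The equation becomes
\begin{equation}\label{eq:null}
2v_{\tau\lambda}-\Delta_yv+v^3=F.
\end{equation}
The lines on which $(\tau,y)$ is constant are null lines. Define
\[
\Mo=\sup\iint\Big(\int_\R v_\lambda^2\,d\lambda\Big)\Big(\int_\R v^2\,d\lambda\Big)\,dy\,d\tau,
\]
where the supremum is over all frames. This quantity controls the norms that we need.

\begin{lemma}\label{lem:lines}
One has $\|v\|_{L^4_tL^{16/3}_x}\lesssim\Mo^{1/4}$, and
\begin{equation}\label{eq:cube}
\|\Delta_h(v^3)\|_{L^{4/3}}\lesssim|h|^{3/4}\Mo^{3/4},\qquad h\in\R^{1+4}.
\end{equation}
\end{lemma}

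\begin{proof}
For $f\in H^1(\R)$, set $A=\|f\|_{L^2}$ and $B=\|f'\|_{L^2}$. One has $\|\Delta_hf\|_{L^2}\lesssim|h|^{3/4}A^{1/4}B^{3/4}$ and $\|f\|_{L^8}\lesssim A^{5/8}B^{3/8}$. Hence
\[
\|\Delta_h(f^3)\|_{L^{4/3}}^{4/3}\lesssim\big(\|\Delta_hf\|_{L^2}\|f\|_{L^8}^2\big)^{4/3}\lesssim|h|A^2B^2.
\]
Moreover, $\|\Delta_hf\|_{L^4}^4\le\|\Delta_hf\|_{L^2}^2\|\Delta_hf\|_{L^\infty}^2\lesssim\min(|h|^3B^4,A^3B)$, so that
\[
\int_\R\|\Delta_hf\|_{L^4}^4\frac{dh}{h^2}\lesssim A^2B^2.
\]
Apply both inequalities on every null line in a given direction, and integrate over the lines. Then expand a general vector in a fixed basis of $\R^{1+4}$ consisting of null vectors. This yields \eqref{eq:cube}, as well as
\[
\int_{\R^4}\|\Delta_{(0,h)}v\|_{L^4}^4\frac{dh}{|h|^5}\lesssim\Mo.
\]
The Sobolev embedding $\dot B^{1/4}_{4,4}(\R^4)\subseteq L^{16/3}(\R^4)$ at each time concludes the proof.
\end{proof}

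Fix a frame and a $\varrho$ such that $F$ is supported in $\Omega_\varrho=\{|\tau|,|\lambda|<\varrho\}$. Write $\lb h\rb=\int_{-\varrho}^\varrho h\,d\lambda$ and $[h]=h|_{\lambda=\varrho}-h|_{\lambda=-\varrho}$. For $|\tau|\le\varrho$, set
\[
m=\lb v_\lambda^2\rb,\qquad j=-\lb v_\lambda\nabla_yv\rb,\qquad n=\lb v^2\rb.
\]
These functions are smooth and compactly supported in $y$. With convolution in $y$, define
\[
\Phi=m*\frac y{|y|},\qquad\Psi=-\sum_kj_k*\frac{y_k}{|y|},\qquad U=\operatorname{div}_y\Phi=m*\frac2{|y|},
\]
and extend them by zero to $|\tau|>\varrho$. By \eqref{eq:flux},
\begin{equation}\label{eq:weights}
\sup_\tau\int(m+|j|)\,dy+\|\Phi\|_{L^\infty}+\|\Psi\|_{L^\infty}\lesssim H.
\end{equation}

\begin{proposition}\label{prop:Morawetz}
One has
\[
2\pi\int_{-\varrho}^\varrho\int mn\,dy\,d\tau\le CH^2+\int_{\Omega_\varrho}U\Big(\frac{vF}2-\frac{v^4}4\Big)+\Big|\int F(\Psi v_\lambda-\Phi\cdot\nabla_yv)\Big|.
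\]
In particular, $\Mo<\infty$.
\end{proposition}

\begin{proof}
In this proof all gradients and Latin indices refer to $y$, and repeated indices are summed. Multiply \eqref{eq:null} by $v_\lambda$ and by $-v_k$, and use the identity
\[
v_\tau v_\lambda-\tfrac12|\nabla v|^2-\tfrac14v^4=\partial_\lambda(vv_\tau)-\tfrac14\Delta_y(v^2)+\tfrac14v^4-\tfrac12vF,
\]
which also follows from \eqref{eq:null}. After integration in $\lambda$ one obtains
\begin{align*}
\partial_\tau m+\partial_kj_k&=\lb Fv_\lambda\rb-\big[\tfrac12|\nabla v|^2+\tfrac14v^4\big],\\
\partial_\tau j_k+\partial_l\lb v_kv_l\rb&=\partial_k\big(\tfrac14\Delta_yn-\lb\tfrac14v^4-\tfrac12vF\rb\big)-\lb Fv_k\rb+[v_\tau v_k]-\partial_k[vv_\tau].
\end{align*}
Set $M(\tau)=\int\Phi\cdot j\,dy=\int\Psi m\,dy$, so that $|M|\lesssim H^2$. Let $G(y)$ be the Hessian of $|y|$. Since $-\Delta_yU=8\pi m$ on $\R^3$,
\begin{align*}
M'(\tau)&=\iint G_{kl}(y-y')\big(\lb v_kv_l\rb(y)m(y')-j_k(y)j_l(y')\big)\,dy\,dy'+2\pi\int mn\,dy\\
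&\quad+\int U\lb\tfrac14v^4-\tfrac12vF\rb\,dy+\int\lb F(\Psi v_\lambda-\Phi\cdot\nabla v)\rb\,dy\\
&\quad+\int\Phi\cdot[v_\tau\nabla v]+U[vv_\tau]-\Psi\big[\tfrac12|\nabla v|^2+\tfrac14v^4\big]\,dy.
\end{align*}
After symmetrization, the first term is the integral of $\frac12G(y-y')\xi\cdot\xi$ over $(\lambda,y,\lambda',y')$, where
\[
\xi=v_\lambda(\lambda',y')\nabla v(\lambda,y)-v_\lambda(\lambda,y)\nabla v(\lambda',y').
\]
It is nonnegative because $G\ge0$. On each of the null hyperplanes $\{\lambda=\pm\varrho\}$, the integral of $v_\tau^2+|\nabla v|^2+v^4$ is $O(H)$. By \eqref{eq:weights} and Hardy's inequality on $\R^3$, the integral in $\tau$ of the last line is therefore $O(H^2)$. Integration of $M'$ proves the inequality. Since $F\in C_c^\infty$, its right-hand side is bounded from above uniformly in $\varrho$ and in the frame. Hence $\Mo<\infty$, by monotone convergence.
\end{proof}

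\subsection{The perturbation}

The most dangerous error term is $w\,\partial(v^3)$. We estimate it by moving a quarter of a derivative onto $w$.

\begin{lemma}\label{lem:dual}
Let $\mathbf e\in\R^{1+4}$ be a unit vector, and let $K,B>0$. Suppose that $\varphi\in L^1$ satisfies $\|\varphi\|_{L^4}\le B$ and $\|\Delta_{h\mathbf e}\varphi\|_{L^4}\le B(Kh)^{3/4}$ for $0<h\le1/K$. Then
\[
\Big|\int\varphi\,\partial_{\mathbf e}(v^3)\Big|\lesssim K^{1/4}B\Mo^{3/4}.
\]
\end{lemma}

\begin{proof}
Since $\Delta_{2h\mathbf e}=\Delta_{h\mathbf e}^2+2\Delta_{h\mathbf e}$, the difference quotients telescope:
\[
\partial_{\mathbf e}(v^3)=K\Delta_{\mathbf e/K}(v^3)-\sum_{i\ge1}\frac1{2h_i}\Delta_{h_i\mathbf e}^2(v^3),\qquad h_i=2^{-i}/K.
\]
The partial sums converge pointwise and boundedly. In each term of the series, move one difference onto $\varphi$. By \eqref{eq:cube}, the $i$-th term contributes $O(2^{-i/2}K^{1/4}B\Mo^{3/4})$, and the first term on the right contributes $O(K^{1/4}B\Mo^{3/4})$.
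\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability} for $d=4$]
Let $\ff$ and $w$ be smooth and compactly supported, and let $c\le1$. We first show that, for $c$ small,
\begin{equation}\label{eq:boot4}
\mathcal I\le E\quad\Longrightarrow\quad\Mo\lesssim E^2\ \text{ and }\ \mathcal I\le E/2.
\end{equation}
Suppose that $\mathcal I\le E$. Then $H\le3E$, by \eqref{eq:H}. Write $W=\|w\|_Z\le cE^{-1/2}$, and take $\varrho$ so large that $w$ is supported in $\Omega_\varrho$. One has
\[
F\partial v=-w\,\partial(v^3)-(3vw^2+w^3)\partial v.
\]
By H\"older's inequality, Lemma \ref{lem:lines} and \eqref{eq:Z4},
\begin{equation}\label{eq:lower}
\begin{split}
\int|3vw^2+w^3||\partial v|&\lesssim E^{1/2}\big\||v|+|w|\big\|_{L^4_tL^{16/3}_x}\|w\|^2_{L^{8/3}_tL^{32/5}_x}\\
&\lesssim c^2E^{1/2}(\Mo^{1/4}+1).
\end{split}
\end{equation}

We now estimate the terms in Proposition \ref{prop:Morawetz}. By Young's inequality, $\frac12vF-\frac14v^4\le Cw^4$. For fixed $(\tau,\lambda)$, Bernstein's inequality gives $\|w_K\|_{L^\infty_y}\lesssim K^{3/4}\|w_K\|_{L^4_y}$. Splitting the following integral at $|y-y'|=1/K$, we obtain
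\[
\sup_{y'}\int\frac{w_K^4}{|y-y'|}\,dy\lesssim K\|w_K\|_{L^4_y}^4.
\]
By \eqref{eq:weights} and the triangle inequality in the weighted $L^4$ space, $\int Uw^4\lesssim EW^4$.

Next, $\Psi$ does not depend on $\lambda$. So Lemma \ref{lem:dual} applies to $\varphi=\Psi w_K$ in the direction of $\partial_\lambda$, with $B\lesssim E\|w_K\|_{L^4}$. For a unit vector $\mathbf e$ in the $y$ variables, one has $|\Delta_{h\mathbf e}(y/|y|)|\lesssim\min(1,h/|y|)$. Thus $\|\Delta_{h\mathbf e}\Phi\|_{L^4_y}\lesssim Eh^{3/4}$, uniformly in $\tau$. By Bernstein's inequality again,
\[
\|\Delta_{h\mathbf e}(\Phi w_K)\|_{L^4}\lesssim E\big(Kh+(Kh)^{3/4}\big)\|w_K\|_{L^4}.
\]
So Lemma \ref{lem:dual} also applies to $\Phi_kw_K$ in the direction of $\partial_{y_k}$. Summation over $K$ gives
\[
\Big|\int w\,(\Psi\partial_\lambda-\Phi\cdot\nabla_y)(v^3)\Big|\lesssim EW\Mo^{3/4}.
\]
Combine these bounds with \eqref{eq:lower}, let $\varrho\to\infty$, and take the supremum over all frames:
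\[
\Mo\lesssim E^2+E^{1/2}\Mo^{3/4}+E^{3/2}\Mo^{1/4}.
\]
Since $\Mo$ is finite, $\Mo\lesssim E^2$, with a constant that does not depend on $c$.

To estimate $\mathcal I$, let $\Omega$ be one of the half-spaces in \eqref{eq:H}, with boundary $\Sigma$. Set $V=v^3$ and $V_K(t,x)=K\int_0^{1/K}V(t+h,x)\,dh$. Then
\[
\int_\Omega w_K\partial_tV=\int_\Omega w_K\partial_tV_K-\int_\Omega(V-V_K)\partial_tw_K+\int_\Sigma w_K(V-V_K)\,dx.
\]
By \eqref{eq:cube}, the first two terms are $O(K^{1/4}\|w_K\|_{L^4}\Mo^{3/4})$. For the third term, Bernstein's inequality in $t$ gives $\|w_K\|_{L^4(\Sigma)}\lesssim K^{1/4}\|w_K\|_{L^4}$. By \eqref{eq:flux}, the $L^{4/3}$ norm of $V$ on any translate of $\Sigma$ is $O(H^{3/4})$. Together with \eqref{eq:lower}, this shows that
\[
\mathcal I\lesssim W(\Mo^{3/4}+E^{3/4})+c^2E\lesssim cE,
\]
which proves \eqref{eq:boot4}.

The implication \eqref{eq:boot4} holds for each pair $(v_\theta,F_\theta)$. The corresponding quantity $\mathcal I$ is continuous in $\theta$ and vanishes at $\theta=0$. Hence $H\le3E$ and $\Mo\lesssim E^2$ at $\theta=1$.

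By Lemma \ref{lem:lines}, we can divide $\R$ into $O(E^2)$ intervals on which the $L^4_tL^{16/3}_x$ norm of $v$ is less than a small absolute constant. On each of them,
\[
\|(v+w)^3\|_{L^1_tL^2_x}\lesssim\|v\|^2_{L^4_tL^{16/3}_x}\|v\|_{L^2_tL^8_x}+\|w\|_{S(\R)}^3.
\]
By \eqref{eq:Strichartz} and \eqref{eq:S4}, the norms of $v$ in $L^2_tL^8_x$ and $L^3_tL^6_x$ are then $O(E^{1/2})$ on each interval. Thus $\|v\|_{S(\R)}\lesssim E^{7/6}$.
\end{proof}

\section{Stability in three dimensions}\label{sec:three}

For $d=3$ there are only two transversal variables, and the term $-\Delta_yU$ above has no sign. We use a different argument. In this section $z=(t,x)$ and $|z|=|t|+|x|$.

For $E\ge2$, let $\Cl(E)$ be the class of regular pairs $(v,F)$ such that
\[
\sup_t\En(v[t])\le E,\qquad\sup_{|\Lambda|\le E^6}\|F\circ\Lambda\|_{L^1_tL^2_x}\le E^{-1}.
\]
This class is invariant under translations and scaling, and its elements satisfy $\|F\partial v\|_{L^1}\lesssim1$. Set
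\[
\Gamma(E)=\sup\{\|v\|_{L^8}^8\mid(v,F)\in\Cl(E)\}.
\]
The $L^8$ norm is invariant under scaling and Lorentz transformations, and
\begin{equation}\label{eq:L8}
\|v\|_{L^8}^2\le\|v\|_{L^\infty_tL^6_x}\|v\|_{L^4_tL^{12}_x}.
\end{equation}
By Section \ref{sec:forced} and \eqref{eq:Strichartz}, $\Gamma$ is bounded on bounded sets.

\begin{proposition}\label{prop:poly}
There exists a $q>0$ such that $\Gamma(E)\lesssim E^q$ for all $E\ge2$.
\end{proposition}

We will use the identities
\begin{equation}\label{eq:virial}
\sum_{j=1}^3\TT^{jj}=e+Q-\frac23v^6,\qquad Q=\frac12\Box(v^2)+v^6-vF.
\end{equation}

\subsection{Concentration of energy}

Let $(v,F)\in\Cl(E)$ and $\eta>0$. We call $(z,r)$, where $z=(t,x)$, \emph{heavy} if $\int_{B(x,r)}e(t,\cdot)\ge(1-\eta)E$. The first lemma says that, unless the momentum is large, nearly all the energy cannot concentrate at two distant points of space-time.

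\begin{lemma}\label{lem:heavy}
There exist $\eta\in(0,1/10)$ and $E_0$ such that the following holds for $E\ge E_0$. Let $(v,F)\in\Cl(E)$ satisfy $|\int J\,dx|\le E/2$ at all times. If $(z_0,r_0)$ and $(z_1,r_1)$ are heavy, then $|z_1-z_0|\le\eta^{-1}\max(r_0,r_1)$.
\end{lemma}

\begin{proof}
Suppose not. We may assume that $z_0=0$, $|z_1|=1$, $t_1\ge0$ and $r_0,r_1\le\eta$. For $E$ large, the local energy inequality gives
\begin{equation}\label{eq:outside}
\int_{|x|>t+\eta}e(t,x)\,dx\le\eta E+C\le2\eta E,\qquad t\ge0.
\end{equation}
Hence $|x_1|\le t_1+2\eta$. It follows that $t_1\ge1/3$, and that $\beta=x_1/t_1$ satisfies $|\beta|\le2$.

Let $0\le\chi\le1$ be a smooth cutoff supported in $B(0,3)$ which equals $1$ on $B(0,2)$. Set $h=|x-\beta t|^2\chi(x)$ and $\zeta=t(t_1-t)$. Test \eqref{eq:div} on $[0,t_1]\times\R^3$ against $\zeta\partial h-h\partial\zeta$:
\[
\int_0^{t_1}\!\!\int\big(\zeta\,\TT^{\mu\nu}\partial_\mu\partial_\nu h+2he\big)=t_1\int(he)(0,x)\,dx+t_1\int(he)(t_1,x)\,dx+O(1).
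\]
The right-hand side is $O(\eta E)$, because $h\le\eta^2$ on the two heavy balls. By \eqref{eq:outside} and \eqref{eq:virial}, for $0\le t\le t_1$,
\begin{align*}
\frac12\int\TT^{\mu\nu}\partial_\mu\partial_\nu h\,dx&=\int\chi\Big(\sum_j\TT^{jj}-2\beta\cdot J+|\beta|^2e\Big)dx+O(\eta E)\\
&\ge(1-|\beta|+|\beta|^2)E+\int\chi\Big(\frac12\Box(v^2)-vF\Big)dx-C\eta E.
\end{align*}
Multiply by $\zeta$ and integrate in time. Note that $\zeta$ vanishes at both endpoints, and that $\int_{|x|\le3}v^2\,dx\lesssim E^{1/3}$. After integration by parts, the last integral thus contributes $O(E^{1/3})$. Since $1-|\beta|+|\beta|^2\ge3/4$ and $he\ge0$, we arrive at $E\lesssim\eta E+E^{1/3}$. This is false for $\eta$ small and $E$ large.
\end{proof}

From now on $\eta$ is fixed. The second lemma says that, at most scales around a given point, the energy travels along the light cone of that point. For $k\in\Z$, set $\Sh_k=\{2^k\le|z|<2^{k+1}\}$ and
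\[
\omega(z)=\frac{2tx}{t^2+|x|^2},\qquad\veps_k=\frac1E\sup_t\int_{\{x\,:\,2^{k-1}\le|z|\le2^{k+2}\}}(e-\omega\cdot J)\,dx.
\]
Note that $|\omega|\le1$.

\begin{lemma}\label{lem:shells}
For all $(v,F)\in\Cl(E)$ one has $\sum_k\veps_k^{12}\lesssim1$.
\end{lemma}

\begin{proof}
The classical Morawetz multiplier $\partial_rv+v/|x|$ from \cite{Mo} gives
\[
\int\frac{|x\times\nabla v|^2}{|x|^3}+\frac{v^6}{|x|}\lesssim E+E^{1/2}\|F\|_{L^1_tL^2_x}\lesssim E.
\]
By \eqref{eq:boost}, the same holds for $v\circ\Lambda$ when $\Lambda$ is a boost of norm $2$ along a coordinate axis. The boost along the $i$-th axis turns $x_i\partial_j-x_j\partial_i$ into a combination of this field and $t\partial_j+x_j\partial_t$, with nonzero coefficients. Using also Hardy's inequality, we see that the scale-invariant quantities
\[
b_k=\int_{2^{k-3}<|z|<2^{k+4}}\frac{|t\nabla v+xv_t|^2}{|z|^3}+\frac{v^6}{|z|}+|F|\Big(|\partial v|+\frac{|v|}{|z|}\Big)
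\]
satisfy $\sum_kb_k\lesssim E$. So it suffices to show that $\veps_k\lesssim(b_k/E)^{1/12}$. By scaling, let $k=0$. Write $b=b_0\lesssim E$ and $B=E(b/E)^{1/12}$.

Let $\varphi$ be a fixed smooth function with compact support in $\{1/8<|z|<16\}$. On the latter set $\int v^2\lesssim b^{1/3}$. By the fundamental theorem of calculus in $t$, the integral of $v^2$ over any time slice of the support of $\varphi$ is $O(b^{1/6}E^{1/2})$. The integral of $|vv_t|$ over such a slice is then $O(b^{1/12}E^{3/4})$. By \eqref{eq:virial} and integration by parts,
\begin{equation}\label{eq:Q}
\sup_{t_0}\Big|\int_{t<t_0}\varphi Q\Big|\lesssim B.
\end{equation}

Consider the conformal multiplier $Y=(t^2+|x|^2,-2tx)$. A direct computation gives
\begin{align*}
\TT^{0\nu}Y_\nu&=(t^2+|x|^2)(e-\omega\cdot J)\\
&=|t\nabla v+xv_t|^2+\frac{t^2-|x|^2}2Q+\frac{t^2+|x|^2}6v^6,\\
\TT^{\mu\nu}\partial_\mu Y_\nu&=-2t\Big(Q-\frac23v^6\Big).
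\end{align*}
The first quantity is nonnegative. By \eqref{eq:Q}, its integral over $\{1/4\le|z|\le8\}$ is $O(B)$. Moreover, $|\TT^{j\nu}Y_\nu|\le\TT^{0\nu}Y_\nu$ by the dominant energy condition, since $|\omega|\le1$.

Now let $\chi\ge0$ be a smooth cutoff supported in $\{1/4\le|z|\le8\}$ which equals $1$ on $\{1/2\le|z|\le4\}$. Test \eqref{eq:div} against $\chi Y$ on $\{t<t_0\}$. The term in which the derivative falls on $\chi$ is $O(B)$, by the previous paragraph. The other terms are $O(B)$ by \eqref{eq:Q} and the definition of $b$. Hence $\int(\chi\TT^{0\nu}Y_\nu)(t_0,x)\,dx\lesssim B$, as required.
\end{proof}

\subsection{Induction on the energy}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
Let $(v,F)\in\Cl(E)$, where $E\ge E_0$ and $E_0$ is a large absolute constant.

First suppose that $|\int J\,dx|>E/2$ at some time. Let $\Lambda$ be the boost of norm $\sqrt3$ in the direction of this momentum. By \eqref{eq:boost}, $v\circ\Lambda$ has energy at most $\frac{\sqrt3}2E+C\le\frac9{10}E$. Since $\sqrt3(9/10)^6<1$, the boosted pair lies in $\Cl(\frac9{10}E)$. Hence $\|v\|_{L^8}^8\le\Gamma(\frac9{10}E)$.

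Next, if there is no heavy $(z,r)$, then $\|v\|_{L^8}^8\le\Gamma((1-\eta)E)$.

In the remaining case Lemma \ref{lem:heavy} applies. Since $e$ is bounded, the heavy radii have a positive infimum. After translation and scaling, $(0,1)$ is heavy and all heavy radii are at least $1/2$. Then
\begin{equation}\label{eq:radius}
(z,r)\text{ is heavy}\quad\Longrightarrow\quad r\ge\tfrac\eta2\max(1,|z|).
\end{equation}

We localize as follows. Let $0\le\chi\le1$ be a smooth cutoff supported in $B(0,1)$ which equals $1$ on $B(0,1/2)$. Given $z_0=(t_0,x_0)$ and $r>0$, let $\tilde v$ solve \eqref{eq:forced}, with the same $F$ and with
\[
\tilde v[t_0]=\chi\Big(\frac{\cdot-x_0}r\Big)v[t_0].
\]
Then $\tilde v=v$ on $\{|z-z_0|\le r/2\}$, by finite speed of propagation. H\"older's inequality gives
\begin{equation}\label{eq:cutoff}
r^{-2}\int_{B(x_0,r)}v(t_0,x)^2\,dx\lesssim E^{1/3}.
\end{equation}
By the identity $\int|\nabla(\chi v)|^2=\int\chi^2|\nabla v|^2-v^2\chi\Delta\chi$, it follows that
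\[
\sup_t\En(\tilde v[t])\le\int_{B(x_0,r)}e(t_0,x)\,dx+CE^{1/3},\qquad\|F\partial\tilde v\|_{L^1}\lesssim1.
\]
We now prove three estimates.

\emph{Step 1: any shell.} If $(z_0,r)$ is not heavy, then $(\tilde v,F)\in\Cl((1-\eta/2)E)$. By \eqref{eq:radius}, this is the case for $k\ge0$, $z_0\in\Sh_k$ and $r=\eta2^{k-2}$. A bounded number of the corresponding sets cover $\Sh_k$. Hence
\begin{equation}\label{eq:step1}
\int_{\Sh_k}v^8\lesssim\Gamma((1-\eta/2)E),\qquad k\ge0.
\end{equation}
The same bound holds on $\{|z|<1\}$.

\emph{Step 2: shells with small $\veps_k$.} Set $\phi_k=\veps_k+E^{-2/3}$. Suppose that $\phi_k\le\phi_*$, where $\phi_*\le1/16$ is a small absolute constant. Let $z_0\in\Sh_k$ and $r=\phi_k2^k$. On $\{t_0\}\times B(x_0,r)$ one has $|\omega-\omega(z_0)|\lesssim\phi_k$. Choose a unit vector $\nu$ with $\omega(z_0)=|\omega(z_0)|\nu$. Since $|J|\le e$, one has $e-\nu\cdot J\le2(e-\omega(z_0)\cdot J)$. Thus
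\[
\int_{B(x_0,r)}(e-\nu\cdot J)(t_0,x)\,dx\lesssim\phi_kE.
\]
By \eqref{eq:flux} and \eqref{eq:cutoff}, the corresponding integral for $\tilde v$ over $\R^3$ is also $O(\phi_kE)$.

Let $\Lambda$ be the boost of norm $\phi_k^{-1/2}$ in the direction $\nu$. By \eqref{eq:boost}, the energy of $\tilde v\circ\Lambda$ is at most $C\phi_k^{1/2}E$. This is at most $\phi_k^{1/4}E$ if $\phi_*$ is small enough. Since $\phi_k^{-1/2}(\phi_k^{1/4}E)^6\le E^6$ and $\phi_k^{1/4}E\ge2$, the boosted pair lies in $\Cl(\phi_k^{1/4}E)$. By covering $\Sh_k$, we obtain
\begin{equation}\label{eq:step2}
\int_{\Sh_k}v^8\lesssim\phi_k^{-4}\Gamma(\phi_k^{1/4}E).
\end{equation}

\emph{Step 3: shells with negligible $\veps_k$.} Let $\mathcal K$ be the set of $k\in\N_0$ such that $\veps_l>E^{-20}$ for some $l$ with $|l-k|\le2$. By Lemma \ref{lem:shells}, $\#\mathcal K\lesssim E^{240}$. So $\N_0\setminus\mathcal K$ consists of $O(E^{240})$ blocks $\{k_1\le k<k_2\}$, where $k_2\le\infty$. We claim that the integral of $v^8$ over the shells of one block is $O(1)$.

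Set $\varrho=2^{k_1-2}$. These shells are covered by the intersections of $\{|z|<2^{k_2}\}$ with
\[
\{t\ge\varrho\},\qquad\{t\le-\varrho\},\qquad\{|x|\ge|t|+\varrho\}.
\]
Let $\Omega$ be one of these three intersections, and set $t_*=\varrho$, $-\varrho$ or $0$, respectively. The set $\Omega$ only meets shells $\Sh_l$ with $\veps_l\le E^{-20}$. On each time slice $\Sh_l(t)$ of such a shell, $\int v^6\lesssim E^{-19}$ by \eqref{eq:flux}.

For fixed $t$, all but two of the nonempty slices $\Sh_l(t)$ are contained in $\{2^{l-1}\le|x|\le2^{l+1}\}$. The inequalities of Sobolev and Hardy therefore give $\sum_l\|v(t)\|^2_{L^6(\Sh_l(t))}\lesssim E$. Hence
\[
\|\mathbf 1_\Omega v\|^6_{L^\infty_tL^6_x}\lesssim(E^{-19})^{2/3}E\le E^{-11}.
\]
For each $z\in\Omega$, the solid light cone between $z$ and $\{t=t_*\}$ lies in $\Omega$. So $v$ coincides on $\Omega$ with the solution to $\Box h=\mathbf 1_\Omega(F-v^5)$, $h[t_*]=v[t_*]$. On each time interval containing $t_*$, \eqref{eq:Strichartz} now yields
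\[
\|\mathbf 1_\Omega v\|_{L^4_tL^{12}_x}\lesssim E^{1/2}+E^{-11/6}\|\mathbf 1_\Omega v\|^4_{L^4_tL^{12}_x}.
\]
By continuity in the interval, the left-hand side is $O(E^{1/2})$. The claim follows from \eqref{eq:L8}.

\emph{Conclusion.} For $E_0$ large, Lemma \ref{lem:shells} shows that only $O(1)$ indices satisfy $\phi_k>\phi_*$. We use \eqref{eq:step1} for these, and \eqref{eq:step2} for the other indices in $\mathcal K$. Together with Step 3, this gives
\begin{equation}\label{eq:recursion}
\|v\|_{L^8}^8\le C\Gamma((1-\eta/2)E)+C\sum_{k\in\mathcal K,\ \phi_k\le\phi_*}\phi_k^{-4}\Gamma(\phi_k^{1/4}E)+CE^{240}.
\end{equation}
Moreover, $\sum_{k\in\mathcal K}\phi_k^{360}\lesssim\sum_k\veps_k^{360}+E^{-240}\#\mathcal K\lesssim1$.

Let $q\ge1456$, and suppose that $\Gamma(E')\le C_1(E')^q$ for $2\le E'\le(1-\eta/2)E$. Then the right-hand side of \eqref{eq:recursion} is at most
\[
C_1E^q\big(C(1-\eta/2)^q+C\phi_*^{q/4-364}\big)+CE^{240},
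\]
where $C$ does not depend on $q$ or $C_1$. Fix $q$ so that the expression in parentheses is at most $1/2$. Then fix $C_1\ge2C$ so that $\Gamma(E')\le C_1(E')^q$ for $2\le E'\le E_0$. In all cases we obtain $\|v\|^8_{L^8}\le C_1E^q$. The proposition follows by induction over the ranges $E\le(1-\eta/2)^{-n}E_0$, $n\in\N_0$.
\end{proof}

\subsection{The perturbation}

\begin{proof}[Proof of Theorem \ref{thm:stability} for $d=3$]
We first note that there exists a $q_1>0$ such that
\begin{equation}\label{eq:frames}
\|v\circ\Lambda\|_{S(\R)}\le E^{q_1}\qquad\text{for all }(v,F)\in\Cl(E)\text{ and }|\Lambda|\le E^6.
\end{equation}
Indeed, by \eqref{eq:boost}, $h=v\circ\Lambda$ has energy at most $E_1=CE^7$, and its forcing term has norm at most $1$ in $L^1_tL^2_x$. By Proposition \ref{prop:poly}, one can divide $\R$ into $O(E^qE_1^4)$ intervals on which $E_1^{1/2}\|h\|_{L^8}$ is less than a small absolute constant. On each such interval $I$,
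\[
\|h\|_{S(I)}^5\le\|h\|_{L^8}^2\|h\|_{L^4_tL^{12}_x}^3,\qquad\|h\|_{L^4_tL^{12}_x}\lesssim E_1^{1/2}+\|h\|_{S(I)}^5.
\]
A continuity argument gives $\|h\|^5_{S(I)}\lesssim E_1^{1/2}$, and summation proves \eqref{eq:frames}.

Set $a_3=4q_1+4$, let $\ff$ and $w$ be smooth and compactly supported, and define
\[
\mathcal F(\theta)=\sup_{|\Lambda|\le(2E)^6}\|F_\theta\circ\Lambda\|_{L^1_tL^2_x}.
\]
This function is continuous on $[0,1]$, and $\mathcal F(0)=0$. If $\mathcal F(\theta)\le(2E)^{-1}$, then $(v_\theta,F_\theta)\in\Cl(2E)$. In that case, by H\"older's inequality, \eqref{eq:Z3} and \eqref{eq:frames},
\begin{align*}
\mathcal F(\theta)&\lesssim\sup_{|\Lambda|\le(2E)^6}\|w\circ\Lambda\|_{S(\R)}\big(\|v_\theta\circ\Lambda\|_{S(\R)}+\|w\circ\Lambda\|_{S(\R)}\big)^4\\
&\lesssim cE^{3-a_3+4q_1}=cE^{-1}.
\end{align*}
For $c$ small this gives $\mathcal F(\theta)\le(4E)^{-1}$. Hence $(v_1,F_1)\in\Cl(2E)$, and \eqref{eq:frames} concludes the proof.
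\end{proof}

\section{Well-posedness}\label{sec:wp}

\subsection{Global well-posedness results}

Let $p_d$ be given by \eqref{eq:pd}. Then $2<p_d\le8/3$ and $p_4=8/3$.

\begin{proof}[Proof of Theorem \ref{thm:Besov}]
Write $s=s_*(p)+\veps$ and $X=X_{p_d}^{s_*(p_d)+\veps}$. By \eqref{eq:embed},
\[
X^s_p\subseteq X\subseteq X_4^{s_*(4)+\veps}.
\]
Fix $T>0$, and let $\zeta\in C_c^\infty(\R)$ equal $1$ on $[-T,T]$. By Lemma \ref{lem:linear}, \eqref{eq:Strichartz}, \eqref{eq:Z3} and \eqref{eq:S4}, the operator $L$ is bounded from $X+\Hd$ to $S([-T,T])$.

Let $\ff\in X^s_p+\Hd$, and let $\delta>0$ be small, depending on $T$ and $\veps$. By density, $\ff=\ff'+\ff''$ for some $\ff'\in\Hd$ and $\|\ff''\|_X\le\delta$. Split $\ff''=\ff_0+\ff_1$ as in Lemma \ref{lem:split}, with exponent $p_d$ and parameter $\mu$. Here $\vartheta=2-4/p_d=1/(1+2a_d)$.

By \eqref{eq:potential}, the potential energy of $\ff_0$ is bounded uniformly in $\mu$. Hence, for $\delta$ small and then $\mu$ large,
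\[
\En(\ff'+\ff_0)\le C(\ff')+C\delta^2\mu^{2\vartheta}\le\mu^{2\vartheta}=:E,
\]
and $E\ge2$. Set $w=\zeta L\ff_1$. Since $1-\vartheta=2a_d\vartheta$, Lemma \ref{lem:linear} gives
\[
\|w\|_Z\le C_T\delta\mu^{\vartheta-1}=C_T\delta E^{-a_d}.
\]
For $d=4$ it also gives $\|w\|_{L^{8/3}_tL^{32/5}_x}\le C_T\delta$. If $C_T\delta\le c$, then Theorem \ref{thm:stability} provides a solution $v\in S(\R)$ to \eqref{eq:perturbed} with data $\ff'+\ff_0$. On $[-T,T]$, the function $u=v+w$ satisfies $u=L\ff+N(u)$.

By Lemma \ref{lem:perturb}, this solution is unique. So the solutions for different $T$ agree, and they define a global solution. The same lemma shows that $u\in S([-T,T])$ depends analytically on $\ff$. Finally, $u\mapsto N(u)[\,\cdot\,]$ is a bounded polynomial map from $S([-T,T])$ to $C([-T,T],\Hd)$, by \eqref{eq:Strichartz}. Since the linear flow is strongly continuous on $X^s_p+\Hd$, the remaining statements follow.
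\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sobolev} and Corollary \ref{cor:local}]
One has $s_*(p)+s(p)=\frac12+\frac1p$. Thus the theorem follows from Theorem \ref{thm:Besov} and the first embedding in \eqref{eq:embed}.

For the corollary, multiply the data by a smooth cutoff which equals $1$ on $B(0,R)$, and apply the theorem. By finite speed of propagation for $L$ and $N$, the uniqueness argument in Lemma \ref{lem:perturb} also applies on $\{|t|+|x|<R\}$. Hence the solutions for different $R$ agree on these sets, and we can let $R\to\infty$.
\end{proof}

\subsection{Sharpness of the regularity}

Define the Picard iterates by $A_1=L$ and
\[
A_m(\ff)=\sum_{m_1+\dots+m_\alpha=m}N(A_{m_1}(\ff),\dots,A_{m_\alpha}(\ff)),\qquad m\ge2.
\]
These are the Taylor coefficients of the solution map at the origin. If this map is smooth, then each $A_m$ is bounded. This is the case in particular if the equation is quantitatively well posed in the sense of \cite{BT}, the notion used in \cite{RS}. We disprove boundedness by means of the standard focusing example from the theory of local smoothing.

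\begin{proposition}\label{prop:sharp}
Let $2<p<\infty$, $s<\frac12+\frac1p$ and $T>0$. Let $S'$ be a Banach space which embeds continuously into $\mathcal D'((0,T)\times\R^d)$. Then, for some $m$, the estimate
\begin{equation}\label{eq:false}
\|A_m(\ff)\|_{S'}\lesssim\|\ff\|^m_{W^{s,p}\times W^{s-1,p}}
\end{equation}
fails for Schwartz data. The same holds with the norm of $X^s_p$, for $s<s_*(p)$.
\end{proposition}

\begin{proof}
Let $\varphi\ne0$ be a real radial Schwartz function with Fourier support in $\{1\le|\xi|\le2\}$, and set $U_1=\cos(t|D|)\varphi$. Define $U_m\in S(\R)$ by the same recursion as $A_m$, with the Duhamel integrals starting at $-\infty$. Infinitely many $U_m$ are nonzero. Indeed, if $U_m$ were the last nonzero one, then $\Box U_{\alpha m}=-U_m^\alpha\ne0$.

Set $t_0=T/2$. For $R$ large, let $\ff_R$ be the data at time $0$ of the free wave $R^{(d-2)/2}U_1(R(t-t_0),Rx)$. By stationary phase,
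\[
|U_1(t,x)|+|\partial_tU_1(t,x)|\lesssim|t|^{-\frac{d-1}2}\big(1+\big||x|-|t|\big|\big)^{-2d},\qquad|t|\ge1.
\]
Since $\ff_R$ has frequency about $R$, its norm in $W^{s,p}\times W^{s-1,p}$ is $O(R^{-\delta})$, where $\delta=\frac12+\frac1p-s>0$. Moreover,
\[
A_m(\ff_R)(t,x)=R^{\frac{d-2}2}U_{m,R}(R(t-t_0),Rx),
\]
where $U_{m,R}$ is defined like $U_m$, with the integrals starting at $-Rt_0$. By \eqref{eq:Strichartz} and induction on $m$, one has $U_{m,R}\to U_m$ in $S(\R)$ as $R\to\infty$.

By the uniform boundedness principle, there exists an $n$ such that $|\lb u,h\rb|\lesssim\|u\|_{S'}\|h\|_{C^n}$ for all $u\in S'$ and all test functions $h$ supported in a fixed compact neighborhood of $(t_0,0)$. Choose $m$ with $U_m\ne0$ and $m\delta>n+d+1$. Let $h$ be a test function with $\lb U_m,h\rb\ne0$, and set $h_R(t,x)=h(R(t-t_0),Rx)$. Then \eqref{eq:false} would imply
\[
R^{-d-1}\lesssim|\lb A_m(\ff_R),h_R\rb|\lesssim R^{n-m\delta}
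\]
for all large $R$, which is false. The statement for $X^s_p$ follows from the first embedding in \eqref{eq:embed}.
\end{proof}

\end{document}
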